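\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Quat}{\mathbb H}
\newcommand{\Hilb}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\Core}{\mathcal C}
\newcommand{\Lap}{\mathcal L}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ub}{\mathrm{ub}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[The sharp constant in property (T)]{The sharp constant in property (T) for uniformly bounded representations of $\Sp(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the least norm of a uniformly bounded representation of $\Sp(n,1)$, or of a lattice in it, with nonzero first cohomology. It is $(\sqrt n+\sqrt{n-1})^2$ when $n\ge3$ and $(11+4\sqrt7)/3$ when $n=2$, and it is attained by a representation with a proper cocycle. The same number is the threshold for almost invariant vectors.
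\end{abstract}
\maketitle

\section{Introduction}

We state the result first. Representations are strongly continuous and act on complex Hilbert spaces; real spaces may be complexified. The \emph{norm} of a representation $\pi$ is $\|\pi\|_\ub=\sup_g\|\pi(g)\|$, and $\pi$ is \emph{uniformly bounded} if this is finite. A \emph{cocycle} is a continuous map $b$ into $\Hilb_\pi$ such that $b(gh)=\pi(g)b(h)+b(g)$. It is \emph{proper} if $\|b(g)\|\to\infty$ as $g\to\infty$. The first cohomology of $\pi$ vanishes when every cocycle has the form $\pi(g)\xi-\xi$, that is, when every continuous affine action with linear part $\pi$ has a fixed point.

The groups $\Sp(n,1)$, where $n\ge2$, have Kazhdan's property (T), so their unitary representations have no first cohomology. Their uniformly bounded representations can have some. We determine exactly where the change occurs. Put
\[
C_2=\frac{11+4\sqrt7}{3},\qquad C_n=\bigl(\sqrt n+\sqrt{n-1}\bigr)^2\quad\text{when }n\ge3 .
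\]

\begin{theorem}\label{main}
Suppose that $n\ge2$ and that $G_0$ is $\Sp(n,1)$ or a lattice in $\Sp(n,1)$.
\begin{enumerate}
\item[(a)] If $\pi$ is a representation of $G_0$ and $\|\pi\|_\ub<C_n$, then $H^1(G_0,\pi)=0$. If also $\pi$ has almost invariant vectors, then it has a nonzero invariant vector.
\item[(b)] There is a representation of $G_0$ of norm $C_n$ with a proper cocycle.
\item[(c)] If $C>C_n$, then there is a representation of $G_0$ of norm at most $C$ with almost invariant vectors and no nonzero invariant vector.
\end{enumerate}
\end{theorem}

Here is the history of the problem. D.~Fisher and G.~Margulis \cite{FM} showed that a group with property (T) keeps its fixed point property for actions that are nearly isometric. Explicit lower bounds for the admissible norm, for groups satisfying spectral criteria, were given by P.W.~Nowak \cite{Now2} and J.~Koivisto \cite{Koi}. For simple Lie groups of higher rank every norm is admissible, by work of V.~Lafforgue \cite{Laf} and of T.~de Laat and M.~de la Salle \cite{LS}.

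In the other direction, M.~Cowling \cite{Cow} constructed uniformly bounded representations of $\Sp(n,1)$ that approach the trivial representation. Y.~Shalom observed that $\Sp(n,1)$ has a uniformly bounded representation with nonzero cohomology, and conjectured that every hyperbolic group has one with a proper cocycle; see \cite{Now1}. S.~Nishikawa \cite{Nis} found a proper cocycle for $\Sp(n,1)$. I.~Vergara \cite{Ver} gave another construction, and studied property (T) with a prescribed bound on the norm as an invariant of the group. For recent work on these themes, see \cite{BG,DV,GZ}.

These results place the threshold for $\Sp(n,1)$ strictly between $1$ and $\infty$, but leave its value open. As far as we know, the value had not been found for any group for which it lies in this range. Since cocompact lattices are hyperbolic, Theorem~\ref{main} also shows that the norm in Shalom's conjecture cannot be bounded independently of the group. When $n\ge3$, the mean of $C_n$ and $C_n^{-1}$ is the constant $2n-1$ of Cowling and U.~Haagerup \cite{CH}; when $n=2$, it is larger.

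The method is that of F.~Astengo, Cowling and B.~Di Blasio \cite{ACD2}, who found the least norm in the similarity class of a uniformly bounded principal series representation of $\mathrm{SL}(2,\R)$. They make an amenable parabolic subgroup act unitarily at no cost, reduce to the Weyl element by the Bruhat decomposition, and compute its norm with the Mellin transform. For $\Sp(n,1)$, the Weyl element is not diagonal in Mellin variables. However, it preserves an indefinite form, so its norm is determined by one block, and this block can be computed exactly. Our cocycle is Nishikawa's, measured in a different norm, and the splitting of the form goes back to \cite{Cow,CH}.

Section~2 contains general facts, and Section~3 describes the group and the relevant Hilbert spaces. Parts (b), (a) and (c) of the theorem are proved in Sections 4, 5 and 6.

\section{Background}

The first lemma is \cite[Lemma 2.1]{ACD2}.

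\begin{lemma}\label{average}
Suppose that $\pi$ is a uniformly bounded representation of a locally compact group with a closed amenable subgroup $H$. Then $\Hilb_\pi$ has an equivalent Hilbert norm for which $H$ acts unitarily and the norm of $\pi$ is not increased.
\end{lemma}

The next lemma is a standard piece of indefinite geometry.

\begin{lemma}\label{krein}
Let $\Sigma$ be the operator $I\oplus-I$ on a Hilbert space $\Hilb_0\oplus\Hilb_1$, and let $U=(U_{jk})$ be a bounded invertible operator such that $U^*\Sigma U=\Sigma$. Then
\[
\|U\|+\|U\|^{-1}=2\|U_{00}\|.
\]
Further, $\|U\|^2\le\|U\|'\,\|U^{-1}\|'$ for every equivalent Hilbert norm $\|\cdot\|'$ in which $\Sigma$ is unitary.
\end{lemma}

\begin{proof}
Since $(U^*U)^{-1}=\Sigma U^*U\Sigma$, the operator $U^*U+(U^*U)^{-1}$ has norm $\|U\|^2+\|U\|^{-2}$, and is twice the block diagonal part of $U^*U$. The diagonal blocks are $2U_{00}^*U_{00}-I$ and $I+2U_{01}^*U_{01}$. As $U_{01}U_{01}^*=U_{00}U_{00}^*-I$, both have norm $2\|U_{00}\|^2-1$, and the formula follows. Finally, $\|U\|^2$ is the spectral radius of $U^*U=\Sigma U^{-1}\Sigma U$.
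\end{proof}

We shall also use the invariant norm $|\xi|_\pi=\sup_g\|\pi(g)\xi\|$. Applying the variance identity to each norm $\|\pi(g)\cdot\|$, we see that for every probability measure $\mu$ on the group,
\begin{equation}\label{variance}
\int\|\pi(g)\xi-\pi(\mu)\xi\|^2\,d\mu(g)\le\|\pi\|_\ub^2\bigl(|\xi|_\pi^2-|\pi(\mu)\xi|_\pi^2\bigr).
\end{equation}
Constants implied by the symbol $\lesssim$ depend only on $n$.

\section{The group $\Sp(n,1)$}

Write $G$ for $\Sp(n,1)$ and $m$ for $2n-2$. For a quaternion $q$, write $q=q_0+Z$, where $q_0=|q|\cos\theta(q)$ is real and $Z$ is imaginary; we identify the imaginary quaternions with $\R^3$. The group $G$ acts on quaternionic hyperbolic space
\[
D=\{z=(X,q)\in\Quat^{n-1}\times\Quat: q_0>|X|^2\}.
\]
Let $K$ be the stabiliser of $o=(0,1)$, and put
\[
p=p(z,z')=q+\bar q'-2X'^*X .
\]
The stabiliser $P=MAN$ of the boundary point $\infty$ is amenable, and $M=\Sp(n-1)\times\Sp(1)$. The group $N$ preserves $p$. It may be identified with the rest of the boundary, where $q_0=|X|^2$, and its Haar measure is $dX\,dZ$. Elements of $MA$ preserve $\theta(p)$ and multiply $|p|$ by a constant. The Weyl element is the involution $w(X,q)=(Xq^{-1},q^{-1})$. We have $G=P\sqcup PwP$ and
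\begin{equation}\label{inversion}
|p(wz,wz')|=|q|^{-1}|q'|^{-1}|p(z,z')| .
\end{equation}
Let $\nu_o$ be the $K$-invariant probability measure on the boundary, and put $\nu_{go}=g\nu_o$. The map $z\mapsto\nu_z$ is harmonic.

We recall the Fourier analysis of $N$; see \cite{Cow,Tha}. Write a nonzero $\zeta$ in $\R^3$ as $r\omega$, where $r=|\zeta|$, and put $q_\omega=q_0-i\omega\cdot Z$. The complex structure $X\mapsto-X\omega$ identifies $\Quat^{n-1}$ with $\C^m$, with Hermitian product $(X'^*X)_\omega$. Let $\|\cdot\|_\zeta$ be the $L^2$ norm for the probability measure proportional to $e^{-2r|X|^2}dX$. This $L^2$ space is the orthogonal sum of \emph{levels} $E_k^\zeta$, where $E_0^\zeta\oplus\dots\oplus E_k^\zeta$ is the closure of the polynomials of degree at most $k$ in the antiholomorphic variables. The reproducing kernel of $E_k^\zeta$ is
\[
e^{2r(X'^*X)_\omega}L_k^{m-1}(2r|X-X'|^2),
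\]
where $L_k^{m-1}$ is the Laguerre polynomial; in particular, $L_1^{m-1}(t)=m-t$.

A \emph{field} $\Phi=(\Phi_\zeta)$ of functions of $X$ defines the function
\begin{equation}\label{field}
f(X,q)=\int_{\R^3}e^{-rq_\omega}\,\Phi_\zeta(X)\,d\zeta .
\end{equation}
We identify $\Phi$ with the boundary values of $f$. The square of their norm in $L^2(N)$ is a constant multiple of $\int\|\Phi_\zeta\|_\zeta^2\,r^{-m}d\zeta$. Let $P_k$ be the projection onto level $k$, and let $R$ be multiplication by $r$.

A finite measure $\nu$ on $N$ gives the functional $F\mapsto\int e^{-rq_\omega}F(X)\,d\nu$ on $E_k^\zeta$. We denote its norm by $\|\nu_\zeta\|_k$, so that
\begin{equation}\label{levelnorm}
\|\nu_\zeta\|_k^2=\iint e^{-rp_\omega}L_k^{m-1}(2r\Re p)\,d\nu(z)\,d\bar\nu(z').
\end{equation}
Let $\mathcal E$ be the space of measures of total mass zero that have bounded density relative to $\nu_o$. The group $G$ acts on $\mathcal E$. For $\nu$ in $\mathcal E$, define
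\[
Q_0(\nu)=\int\|\nu_\zeta\|_0^2\,\frac{d\zeta}{r^3},\qquad
Q_1(\nu)=\frac1{2n}\int\|\nu_\zeta\|_1^2\,\frac{d\zeta}{r^3}.
\]

\begin{lemma}\label{forms}
The forms $Q_0$ and $Q_1$ are $P$-invariant, and are bounded by a multiple of the squared supremum norm of the density. Their difference $J=Q_0-Q_1$ is $G$-invariant, and
\[
J(\nu)=-\frac{4\pi}{n}\iint\log|p|\,d\nu\,d\bar\nu .
\]
\end{lemma}

\begin{proof}
Write $\theta$ for $\theta(p)$. The mean of $e^{-rp_\omega}$ over $\omega$ is
\[
k(r)=e^{-r|p|\cos\theta}\,\frac{\sin(r|p|\sin\theta)}{r|p|\sin\theta},
\]
and the mean of $\log p_\omega$ is $\log|p|+\theta\cot\theta-1$. Hence, as $\epsilon\to0$,
\[
\int_\epsilon^{1/\epsilon}k(r)\,\frac{dr}r+\log\epsilon\to c-\log|p|-\theta\cot\theta,
\qquad
\int_\epsilon^{1/\epsilon}(\Re p)\,k(r)\,dr\to\theta\cot\theta ,
\]
where $c$ is an absolute constant. Both left hand sides are $O(1+|\log|p||)$, which is integrable for $\nu_o\times\nu_o$. Since $\nu$ has mass zero, \eqref{levelnorm} gives
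\begin{align*}
Q_0(\nu)&=-4\pi\iint\bigl(\log|p|+\theta\cot\theta\bigr)\,d\nu\,d\bar\nu,\\
Q_1(\nu)&=-4\pi\iint\Bigl(\frac{n-1}n\log|p|+\theta\cot\theta\Bigr)\,d\nu\,d\bar\nu .
\end{align*}
The assertions follow; the invariance of $J$ under $w$ comes from \eqref{inversion}.
\end{proof}

Let $\Hilb$ be the Hilbert space obtained from $\mathcal E$ and $Q_0+Q_1$. The space $\mathcal E$ contains every density whose Fourier transform in $Z$ is smooth and compactly supported away from $\zeta=0$. Testing against these, we see that $\Hilb$ is a direct sum $\Hilb_0\oplus\Hilb_1$, and that its dual $\Hilb^*$ consists of all fields $\Phi^0+\Phi^1$ of levels $0$ and $1$ with finite norm
\[
\Bigl(\int\bigl(\|\Phi^0_\zeta\|_\zeta^2+2n\|\Phi^1_\zeta\|_\zeta^2\bigr)\,r^3\,d\zeta\Bigr)^{1/2}.
\]
We also see that continuous densities are dense in $\Hilb$. The group $P$ acts unitarily on each summand.

\begin{lemma}\label{disjoint}
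The subspaces $\Hilb_0$ and $\Hilb_1$ are orthogonal for every equivalent $P$-invariant inner product on $\Hilb$.
\end{lemma}

\begin{proof}
It suffices to show that every bounded intertwiner $T:\Hilb_0^*\to\Hilb_1^*$ of $P$ is zero. The $\Sp(n-1)$-invariant fields are those that are radial in $X$, so $T$ maps radial fields to radial fields. Take $\chi$ in $C_c^\infty(\R^3\setminus\{0\})$, and let $\psi$ be the Schwartz function on $N$ with field $\chi(\zeta)r^m$. Right convolution by $\psi$ is a nonzero multiple of $\chi P_0$, while left convolution by $\psi$ commutes with $T$. The two agree on radial fields, since twisted convolution of radial functions is commutative. Thus $T$ annihilates the radial fields. Their $N$-translates span a dense subspace of $\Hilb_0^*$, because the reproducing kernels span each $E_0^\zeta$.
\end{proof}

We need one more space. Let $\F$ consist of the functions \eqref{field} on $D$ for which $\Phi$ has level $0$ and $\|f\|_\F^2=\int\|\Phi_\zeta\|_\zeta^2\,r\,d\zeta$ is finite. Its reproducing kernel is
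\[
\int e^{-rp_\omega}\,\frac{d\zeta}r=4\pi|p|^{-2}.
\]
By \eqref{inversion}, the Kelvin transform $Wf=|q|^{-2}f\circ w$ is a unitary involution of $\F$. On these functions $R=-\partial/\partial q_0$, and $\|f\|_{\Hilb^*}=\|Rf\|_\F$.

\section{A representation of least norm}

In this section we compute the norm of $w$ on $\Hilb$. We first separate variables, using the calculus of angular momentum.

For imaginary $v$, define $(v\cdot S)F(X)=\frac i2\frac d{dt}F(X+tXv)|_{t=0}$. Then $S\times S=iS$. Put $L=-i\zeta\times\nabla_\zeta$ and $T=L+S$. The operators $T$ generate the action of $\Sp(1)$ on fields, so they preserve level $0$.

Suppose that $F$ is holomorphic for $\omega$ and homogeneous of degree $2\sigma$. Then $(\omega\cdot S)F=\sigma F$, and $\sigma$ is the largest weight in this degree. Hence
\begin{equation}\label{highest}
S^2F=\sigma(\sigma+1)F,\qquad (S\times\omega)F=i(S-\sigma\omega)F .
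\end{equation}
The components of $(S-\sigma\omega)F$ are harmonic polynomials of bidegree $(2\sigma-1,1)$, so they have level $1$.

For $\sigma\in\frac12\N$ and $\ell\in\sigma+\N$, where $\N=\{0,1,\dots\}$, put $\lambda=\ell(\ell+1)$. Let $\mathcal Y_{\sigma,\ell}$ be the space of smooth families $(Y_\omega)$ of such polynomials for which $T^2Y=\lambda Y$. By Frobenius reciprocity, these spaces are nonzero and together span a dense set of families. Let $\Core$ be the span of the functions in $\F$ with fields
\begin{equation}\label{core}
\Phi_\zeta=\phi(r)\,r^{\sigma-1}\,Y_\omega,\qquad \phi\in C_c^\infty(\R^+),\quad Y\in\mathcal Y_{\sigma,\ell}.
\end{equation}
Different \emph{types} $(\sigma,\ell)$ are orthogonal. With $\|Y\|$ computed on the unit sphere,
\[
\int\|\Phi_\zeta\|_\zeta^2\,r^t\,d\zeta=\|Y\|^2\int_0^\infty|\phi|^2r^t\,dr .
\]
We write $\vartheta$ for $r\,d/dr$ acting on $\phi$. The Mellin transform on $L^2(dr/r)$ turns $\vartheta$ into multiplication by $iu$.

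\begin{lemma}\label{symbols}
Suppose that $h$ has field \eqref{core}. Then $WRWh$ lies in $\Core$, and its field is obtained by replacing $\phi$ by
\[
r^{-1}(\lambda-\vartheta^2-\vartheta)\phi .
\]
The boundary values of $|q|^2h$ have a field $\Psi^0+\Psi^1$ of levels $0$ and $1$, and $\Psi^0$ is obtained by replacing $\phi$ by
\[
r^{-2}\bigl(\lambda-\vartheta^2+2n\sigma+(2n-1)\vartheta\bigr)\phi .
\]
Further, $\|\Psi^1\|_{\Hilb^*}\lesssim\|WRWh\|_\F$ for all $h$ in $\Core$.
\end{lemma}

\begin{proof}
Since $\omega\cdot T=\omega\cdot S$, we have $S\cdot TY=\sigma^2Y+Y'$, where $Y'=(S-\sigma\omega)\cdot TY$ has level $1$ and
\[
\|Y'\|\le(\sigma(\sigma+1)\lambda)^{1/2}\|Y\|\le\lambda\|Y\|.
\]
Thus $L^2Y=(T-S)^2Y=(\lambda+\sigma-\sigma^2)Y-2Y'$. Let $\Phi'$ be \eqref{core} with $Y'$ in place of $Y$. Put $y=r\partial_r+1$; this acts on $\phi$ as $\sigma+\vartheta$. We use polar coordinates in $\zeta$, and for the last of the following identities we also use \eqref{highest} and the formula $\nabla=\omega\partial_r-ir^{-1}\omega\times(T-S)$:
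\begin{equation}\label{three}
\begin{aligned}
-r^2\Delta\Phi&=\bigl(\lambda+\sigma-\sigma^2-y(y-1)\bigr)\Phi-2\Phi',\\
-r\Delta(r\Phi)&=\bigl(\lambda+\sigma-\sigma^2-y(y+1)\bigr)\Phi-2\Phi',\\
r\,S\cdot\nabla\Phi&=\sigma y\Phi+\Phi'.
\end{aligned}
\end{equation}
Integration by parts in \eqref{field} shows that $|q|^2h$ is given by \eqref{field} with $\Phi$ replaced by
\begin{equation}\label{times}
-\Delta\Phi+2q_0r^{-1}y\Phi .
\end{equation}

Conjugating the translation $q\mapsto q+t$ by $W$ gives the operator that sends $h$ to
\[
|1+tq|^{-2}\,h\bigl(X(1+tq)^{-1},q(1+tq)^{-1}\bigr).
\]
We differentiate at $t=0$ and use the identity $q^2=2q_0q-|q|^2$, to get
\[
WRWh=2q_0(1+\sigma+q\cdot\partial_q)h+|q|^2Rh-2i\,Z\cdot Sh .
\]
The three terms correspond to
\[
2q_0(\sigma-1-y)\Phi,\qquad -\Delta(r\Phi)+2q_0(y+1)\Phi,\qquad 2S\cdot\nabla\Phi-2q_0\sigma\Phi .
\]
The terms involving $q_0$ cancel. By \eqref{three}, so do those involving $\Phi'$, and what remains is $r^{-1}(\lambda-(y-\sigma)^2-(y-\sigma))\Phi$. This proves the first assertion.

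On the boundary, $q_0=|X|^2$ in \eqref{times}. If $F$ is holomorphic and homogeneous of degree $2\sigma$, then $(2r|X|^2-m-2\sigma)F$ has level $1$ and norm $(m+2\sigma)^{1/2}\|F\|_\zeta$. Therefore
\begin{align*}
r^2\Psi^0&=\bigl(\lambda+\sigma-\sigma^2-y(y-1)+(m+2\sigma)y\bigr)\Phi,\\
r^2\Psi^1&=-2\Phi'+(2r|X|^2-m-2\sigma)\,y\Phi .
\end{align*}
The first line is the stated formula. Each of the two terms in the second line commutes with $\Sp(1)$ and changes the weight of $\omega\cdot S$ by a fixed amount, so it keeps different types orthogonal. The final estimate now follows from the Plancherel theorem and the inequality
\[
\lambda^2+(m+2\sigma)(\sigma^2+u^2)\lesssim(\lambda+u^2)^2+u^2 . \qedhere
\]
\end{proof}

Put $x_n=\max\{2n-1,\,1+4n/3\}$, so that $C_n+C_n^{-1}=2x_n$.

\begin{lemma}\label{norm}
The action of $G$ on $\mathcal E$ extends to a representation $\pi_0$ on $\Hilb$. The block of $\pi_0(w)$ on $\Hilb_0$ has norm $x_n$, and $\|\pi_0\|_\ub=\|\pi_0(w)\|=C_n$.
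\end{lemma}

\begin{proof}
Take $h$ in $\Core$ and put $f=Wh$. By Lemma \ref{symbols}, $f\in\Hilb_0^*$ and $\|f\|_{\Hilb^*}=\|WRWh\|_\F$. These functions $f$ are dense in $\Hilb_0^*$, since $\lambda+u^2-iu$ is nonzero for almost all $u$.

The function $f\circ w=|q|^2h$ is bounded and continuous on the closure of $D$, and hence so is $f$. Replacing $q$ by $q+t$ and letting $t$ tend to $0$, we see that the pairing of $f$ with an element of $\mathcal E$ is given by integration. Thus
\[
\langle w\nu,f\rangle=\int|q|^2h\,d\nu=\langle\nu,\Psi^0+\Psi^1\rangle
\qquad\forall\nu\in\mathcal E .
\]
By Lemma \ref{symbols}, the map $f\mapsto\Psi^0$ has norm equal to the supremum over $\sigma$, $\ell$ and $u$ of the square root of
\[
\frac{(\lambda+u^2+2n\sigma)^2+(2n-1)^2u^2}{(\lambda+u^2)^2+u^2}.
\]
This fraction is at most the larger of $(1+2n\sigma/(\lambda+u^2))^2$ and $(2n-1)^2$. If $\sigma\ne0$, then $\sigma/\lambda\le1/(\sigma+1)\le2/3$. So the supremum is at most $x_n$. The value $2n-1$ is approached when $\sigma=\ell=0$ and $u\to0$, and the value $1+4n/3$ occurs when $\sigma=\ell=\frac12$ and $u=0$. Hence the supremum is $x_n$.

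The map $f\mapsto\Psi^1$ is also bounded, so $Q_0(w\nu)\lesssim\|\nu\|^2$. Since $Q_1(w\nu)=Q_0(w\nu)-J(\nu)$, the involution $w$ is bounded on $\Hilb$. It preserves $J$, and its block on $\Hilb_0$ is the transpose of $f\mapsto\Psi^0$. By Lemma \ref{krein}, its norm is $C_n$. The Bruhat decomposition gives $\|\pi_0\|_\ub=C_n$, and strong continuity may be checked on continuous densities.
\end{proof}

\begin{corollary}\label{proper}
The cocycle $b(g)=\nu_{go}-\nu_o$ for $\pi_0$ is proper.
\end{corollary}

\begin{proof}
On $\mathcal E$, we may replace the kernel $-\log|p|$ of $J$ by
\[
k(z,z')=-\log\frac{|p(z,z')|}{|p(z,o)|\,|p(z',o)|}.
\]
This kernel is $K$-invariant and bounded below on the boundary, and tends to $+\infty$ at the diagonal. So $J(b(g))$ is a positive multiple of $\iint k\,d\nu_{go}\,d\nu_{go}-\iint k\,d\nu_o\,d\nu_o$. As $go$ tends to a boundary point, $\nu_{go}$ tends to the point mass there. Hence $\|b(g)\|^2\ge J(b(g))\to\infty$.
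\end{proof}

\section{Fixed points}

We now show that a representation with nonzero cohomology cannot have smaller norm than $\pi_0$. Fix a smooth, symmetric, compactly supported, $K$-bi-invariant probability density $\mu$ on $G$ that is positive near the identity.

The first step is to produce a harmonic cocycle. For unitary representations, limiting arguments of this kind are due to Mok, Korevaar and Schoen, and Shalom. Here the energy is not invariant, so we use spectral theory instead.

\begin{lemma}\label{harmonic}
Suppose that $\pi$ is uniformly bounded and $H^1(G,\pi)\ne0$. Then there are a representation $\rho$, with $\|\rho\|_\ub\le\|\pi\|_\ub$, and a nonconstant harmonic map $b:D\to\Hilb_\rho$ such that $b(gz)=\rho(g)b(z)+b(go)$.
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the Banach space of cocycles that vanish on $K$, with the supremum norm on a compact generating neighbourhood of the identity. Every cohomology class meets $\mathcal Z$. Define $\delta:\Hilb_\pi^K\to\mathcal Z$ and $\alpha:\mathcal Z\to\Hilb_\pi^K$ by
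\[
\delta\xi(g)=\pi(g)\xi-\xi,\qquad \alpha b=\int b\,d\mu .
\]
Then $\alpha\delta=\pi(\mu)-I$, and $\pi(\mu)$ is power bounded. So the spectrum of $\alpha\delta$, and hence that of $\delta\alpha$, contains no positive number. By hypothesis, $\delta\alpha$ is not surjective. Thus $0$ lies on the boundary of its spectrum, and there are unit vectors $b_j$ in $\mathcal Z$ such that $\delta\alpha b_j\to0$.

Replace $b_j$ by $b_j+\delta\alpha b_j$, which is the function $g\mapsto\int b_j(gh)\,d\mu(h)-\alpha b_j$. The norms then tend to $1$, and the sequence becomes equicontinuous on compact sets. It therefore defines a nonzero continuous cocycle $b$ with values in an ultrapower of $\Hilb_\pi$, and $\int b\,d\mu$ is an invariant vector. On the closed span of $b(G)$, the representation is strongly continuous and has norm at most $\|\pi\|_\ub$.

Let $\rho$ be the quotient of this representation by its invariant vectors. Since $G$ has no nonzero homomorphism into a vector space, $\rho$ has no nonzero invariant vectors and the image of $b$ is not zero. In the quotient, $\int b(gh)\,d\mu(h)=b(g)$. So $b$ is a smooth function on $D=G/K$. Its Laplacian has the form $go\mapsto\rho(g)\xi$, and the same mean value property gives $\rho(\mu)\xi=\xi$. By \eqref{variance}, $\xi$ is invariant, and hence zero.
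\end{proof}

Let $\A$ be the space of harmonic functions on $D$ modulo constants. We use two classical facts \cite{Hel,Kos}. First, the Poisson transform is injective on measures on the boundary. Second, each $K$-isotypic subspace $\A_\tau$ of $\A$ is irreducible or zero. Let $\A_1$ be the one isomorphic to the complexified cotangent space at $o$.

\begin{lemma}\label{transfer}
Suppose that $\pi$ is uniformly bounded and $H^1(G,\pi)\ne0$. Then $\Hilb$ has an equivalent Hilbert norm in which $\pi_0$ has norm at most $\|\pi\|_\ub$.
\end{lemma}

\begin{proof}
Put $C=\|\pi\|_\ub$. Take $b$ from Lemma \ref{harmonic}; we may assume that its values span a dense subspace. The map $\eta\mapsto\eta\circ b$ identifies $\Hilb_\rho^*$ with a nonzero Hilbert space $\mathcal U$, continuously included in $\A$, on which $G$ acts by translations with norm at most $C$. By Lemma \ref{average}, we may assume that $K$ acts unitarily on $\mathcal U$.

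In the same way, the map $z\mapsto\nu_z-\nu_o$ identifies $\Hilb^*$ with a subspace $\mathcal V$ of $\A$; here we use the injectivity of the Poisson transform. The form dual to $J$, which we again call $J$, is invariant on $\mathcal V$ and is given by a bounded invertible operator. By Schur's lemma, $J$ is definite on each $\A_\tau$ that occurs in $\mathcal V$. Writing $\varphi_\tau$ for the component of $\varphi$ in $\A_\tau$, we obtain an equivalent norm on $\mathcal V$ by setting
\[
\|\varphi\|_*^2=\sum_\tau|J(\varphi_\tau)| .
\]

Every nonzero closed invariant subspace of $\mathcal U$ or $\mathcal V$ contains a function whose differential at $o$ is not zero, and so contains $\A_1$. Consider the closed invariant subspace of $\mathcal V$ generated by $\A_1$. Its $J$-orthogonal complement is invariant and does not contain $\A_1$, so is zero. Thus $\A_1$ generates $\mathcal V$. Consequently, every $\A_\tau$ that occurs in $\mathcal V$ also occurs in $\mathcal U$. On it, the squared norm of $\mathcal U$ is $\beta_\tau|J|$, for some positive $\beta_\tau$.

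The matrix of a translation between these $K$-types does not depend on the ambient space. By compression from $\mathcal U$, the matrix of each $g$ is bounded by $C$ for the squared norm $\sum\beta_\tau|J(\varphi_\tau)|$. It is the $J$-adjoint of the matrix of $g^{-1}$, so it is also bounded by $C$ for $\sum\beta_\tau^{-1}|J(\varphi_\tau)|$. The three lines theorem, applied to the weights $\beta_\tau^{z}$ on finite sums of $K$-types, shows that it is bounded by $C$ for $\|\cdot\|_*$. The dual norm on $\Hilb$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts (a) and (b)]
Suppose first that $H^1(G,\pi)\ne0$. By Lemmas \ref{transfer} and \ref{average}, $\Hilb$ has an equivalent $P$-invariant Hilbert norm in which $\pi_0$ has norm at most $\|\pi\|_\ub$. By Lemma \ref{disjoint}, $I\oplus-I$ is unitary in this norm. Lemmas \ref{krein} and \ref{norm} now give $C_n\le\|\pi\|_\ub$.

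Next, let $G_0$ be a lattice. It is finitely generated, and has a Borel fundamental domain for which the word length of the return cocycle of each $g$ in $G$ is square integrable. This is clear for cocompact lattices, and is due to Shalom \cite[Section 3]{Sha} in general. A cocycle of $G_0$ for a uniformly bounded representation $\pi$ grows at most linearly. So the associated affine action may be induced to an affine action of $G$ on $L^2(G/G_0;\Hilb_\pi)$, where we may assume that $\Hilb_\pi$ is separable. The induced action is measurable, hence continuous, and its linear part has norm at most $\|\pi\|_\ub$. If $\|\pi\|_\ub<C_n$, then it has a fixed point. This is an essentially constant equivariant map from $G$ to $\Hilb_\pi$, whose value is fixed by $G_0$. Hence $H^1(G_0,\pi)=0$.

If $\pi$ has almost invariant vectors and no nonzero invariant vector, then the coboundary map is injective and not bounded below. By the open mapping theorem, $H^1(G_0,\pi)\ne0$. This completes the proof of (a). For (b), restrict the cocycle of Corollary \ref{proper} to $G_0$. The restriction of $\pi_0$ has norm at most $C_n$, and equality follows from (a).
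\end{proof}

\section{Almost invariant vectors}

For $0<s<1$, let $\pi_s$ be the spherical principal series representation, realised on densities on $N$, that preserves the form $J_s(\nu)=\iint|p|^{-s}\,d\nu\,d\bar\nu$. The transpose of $\pi_s(w)$ is $f\mapsto|q|^{-s}f\circ w$. The matrix coefficients of $\pi_s$ vanish at infinity, and its spherical function tends to $1$ as $s\to0$.

Let $\nabla$ now denote the left invariant horizontal gradient on $N$, normalised so that $\Lap=\nabla^*\nabla$ is $(m+2k)R$ on level $k$. We quote two results of Cowling \cite{Cow}; see also \cite{ACD1}. First, for some nonzero real $c(s)$,
\[
J_s(\nu)=c(s)\sum_{k\ge0}\frac{\Gamma(k-1+s/2)}{\Gamma(k+2n-s/2)}\int\|\nu_\zeta\|_k^2\,r^{s-3}\,d\zeta .
\]
Second, $\pi_s$ is uniformly bounded for the norm $\|\Lap^{(s-2n-1)/2}\nu\|_2$.

We replace the coefficients in the sum by their absolute values. This gives an equivalent $P$-invariant norm, which we use from now on. The coefficient with $k=0$ has the opposite sign to all the others. By Lemma \ref{krein} and the Bruhat decomposition,
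\[
\|\pi_s\|_\ub+\|\pi_s\|_\ub^{-1}=2x(s),
\]
where $x(s)$ is the norm of the level $0$ block of $\pi_s(w)$.

Put $\kappa=1-s/2$. On level $0$, the dual norm is a multiple of $\|R^\kappa f\|_\F$. So $x(s)$ is the norm on $\F$ of
\[
B(\kappa)=R^\kappa P_0\,|q|^{2\kappa}\,WR^{-\kappa}.
\]
For $f$ and $f'$ in $\Core$, the number $\langle B(\kappa)f,f'\rangle_\F$ is a constant multiple of
\[
\int_N|q|^{2\kappa}\,(WR^{-\kappa}f)\,\overline{R^{\bar\kappa+m+1}f'}\,dX\,dZ .
\]
This defines a holomorphic function of $\kappa$, of polynomial growth in the strip where $0\le\Re\kappa\le1$. Since $B(\kappa)$ commutes with $M$, we may treat the $M$-invariant functions and their orthogonal complement separately.

\begin{lemma}\label{noninvariant}
On the complement of the $M$-invariant functions, $\limsup_{\kappa\uparrow1}\|B(\kappa)\|\le x_n$.
\end{lemma}

\begin{proof}
The group $N$ has homogeneous dimension $4n+2$ and gauge $|q|^{1/2}$. For Schwartz functions $F$, we have Hardy's inequality
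\[
\||q|^{-k/2}F\|_2\lesssim\||q|^{-(k-1)/2}\nabla F\|_2\qquad(1\le k\le2n).
\]
It also holds when $k=2n+1$ if $F$ has mean zero on each $M$-orbit. Indeed, $F$ then has mean zero on each dyadic annulus, and we may sum the Poincar\'e inequalities \cite{Jer} on the annuli.

Let $h=h_0+h_1$, where $h_k$ is a Schwartz function of level $k$ with mean zero on $M$-orbits. Put $\phi_\tau=|q|^{2i\tau}$ and $e(\tau)=|\tau|(1+|\tau|)^{2n}$. Consider the left invariant differential operators
\[
D_0=m^{-1/2}\nabla\nabla_Z^n,\qquad D_1=\nabla\nabla_Z^{n-2}\bigl(\Lap^2-(m+2)^2R^2\bigr),
\]
which are homogeneous of degree $2n+1$. By Leibniz' rule and Hardy's inequality,
\[
\|D_k(\phi_\tau h_k)-\phi_\tau D_kh_k\|_2\lesssim e(\tau)\|\nabla^{2n+1}h_k\|_2\lesssim e(\tau)\|R^{n+1/2}h_k\|_2 .
\]
From the eigenvalues of $\Lap$, we see that $\|R^{n+1/2}P_0F\|_2\le\|D_0F\|_2$, with equality on level $0$. Likewise $\|R^{n+1/2}P_0F\|_2\lesssim\|D_1F\|_2$, while $D_1h_1=0$. On level $0$, the norm $\|R^{n+1/2}\cdot\|_2$ is a multiple of that of $\Hilb^*$. Therefore, for some constant $c$,
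\[
\|P_0(\phi_\tau h)\|_{\Hilb^*}\le\|h_0\|_{\Hilb^*}+c\,e(\tau)\|h\|_{\Hilb^*}.
\]
This extends by density to all $h$ in $\Hilb^*$ orthogonal to the $M$-invariant fields. Indeed, the relevant pairings are with elements of $\mathcal E$.

Take $h=(R^{-1-i\tau}f)\circ w$. Lemma \ref{norm} shows that
\[
\|B(1+i\tau)\|\le x_n+c\,C_n\,e(\tau).
\]
The same argument, with $\nabla\nabla_Z^{n-1}$ in place of $D_0$ and with the unitarity of $W$, gives $\|B(i\tau)\|\lesssim1+e(\tau)$. The function $\log|\langle B(\kappa)f,f'\rangle_\F|$ is at most the Poisson integral of its values on the edges of the strip. As $\kappa$ increases to $1$, the harmonic measure concentrates at the point $1$, with exponentially decaying tails. The lemma follows.
\end{proof}

\begin{lemma}\label{invariant}
On the $M$-invariant functions, $\limsup_{\kappa\uparrow1}\|B(\kappa)\|\le2n-1$.
\end{lemma}

\begin{proof}
When $\Re a>0$, the field $r^{a-3}/4\pi$ gives the function
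\[
f_a=\Gamma(a-1)\,|q|^{-a}\,\frac{\sin((a-1)\theta)}{\sin\theta},\qquad\theta=\theta(q).
\]
The Mellin transform decomposes the $M$-invariant functions of level $0$, normed by $\|R^\kappa f\|_\F$, in terms of the $f_a$ with $a=s/2+iu$. The function $|q|^{-s}f_a\circ w$ has the same homogeneity as $f_{\bar a}$, so its projection to level $0$ is $\gamma_s(u)f_{\bar a}$, say. The required norm is $\sup_u|\gamma_s(u)|$.

For $M$-invariant functions, the Haar measure is a multiple of
\[
|q|^{2n}\cos^{m-1}\theta\,\sin^2\theta\,d|q|\,d\theta .
\]
We may therefore find $\gamma_s(u)$ by integrating in $\theta$ against $f_{2n+1-\bar a}$, which has the complementary homogeneity. Cauchy's beta integral
\[
\int_0^{\pi/2}\cos^{m-1}\theta\,\cos t\theta\,d\theta
=\frac{2^{-m}\pi\,\Gamma(m)}{\Gamma(\frac{m+1+t}2)\,\Gamma(\frac{m+1-t}2)}
\]
gives
\[
\gamma_s(u)=\frac{\Gamma(a-1)\,\Gamma(2n-\bar a)}{\Gamma(s/2-1)\,\Gamma(2n-s/2)}
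-\frac{\Gamma(a-1)\,\Gamma(2n-\bar a)}{\Gamma(-iu)\,\Gamma(2n-1+iu)} .
\]
As $(s,u)\to(0,0)$,
\[
\gamma_s(u)=\frac{s/2-(2n-1)iu}{s/2+iu}+o(1),
\]
and this fraction has modulus at most $2n-1$. Now fix a positive $\eta$, and suppose that $|u|\ge\eta$. As $s\to0$, the first term of $\gamma_s(u)$ tends uniformly to $0$. By Stirling's formula, the modulus of the second tends uniformly to $|2n-1+iu|/|1-iu|$, which is again at most $2n-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part (c)]
By Lemmas \ref{noninvariant} and \ref{invariant}, $\limsup_{s\to0}\|\pi_s\|_\ub\le C_n$. Choose a sequence $(s_j)$ tending to $0$ such that $\|\pi_{s_j}\|_\ub\le C$, and let $\pi$ be the direct sum of these representations. Its matrix coefficients vanish at infinity, so it has no nonzero $G_0$-invariant vector.

Let $\xi_j$ be a $K$-fixed unit vector in the $j$th summand. Then $\pi(\mu)\xi_j=t_j\xi_j$, where $t_j\to1$. The functions $g\mapsto\pi(g)\xi_j$ are therefore equicontinuous. By \eqref{variance}, $\pi(g)\xi_j-\xi_j\to0$ uniformly near the identity, and hence uniformly on compact sets.
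\end{proof}

Two questions remain. We have not decided whether (c) holds when $C=C_n$. Nor have we computed the threshold for $F_{4(-20)}$, the other group of real rank one with property (T). There the invariant form involves four levels rather than two, and the block of the Weyl element is no longer a scalar multiplier.

\end{document}
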